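\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\coh}{H}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\alb}{alb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\spec}{Spec}
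\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title[The kernel of the cycle map]{On the kernel of the cycle map for zero-cycles over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety with good reduction over a $p$-adic field $K$. Assume that the geometric Brauer group of the special fiber has infinite $p$-torsion. We prove that over every sufficiently ramified finite extension $L/K$ there are zero-cycles of degree zero which are orthogonal to the Brauer group but not divisible by $p$. In particular the cycle map on $\CH_0(X_L)/p$ is not injective, and the dimension of its kernel grows at least linearly in $[L:K]$. It follows that Somekawa's conjecture on the injectivity of the Galois symbol is false for elliptic curves over $p$-adic fields and over number fields: after a finite extension, it fails for every pair of curves with good supersingular reduction. We also find explicit cycles of order $p$ in the kernel and, over each local field of characteristic $p$, a surface with infinitely many zero-cycle classes of order $p$.
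\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:int}

Let $X$ be a smooth, projective, geometrically connected variety of dimension $d$ over a finite extension $K$ of $\Q_p$. Its Chow group of zero-cycles has a filtration
$$\CH_0(X)\supset A_0(X)\supset T(X),$$
where $A_0(X)$ is the kernel of the degree and $T(X)$ is the kernel of the Albanese map. The standard tools for detecting elements of $T(X)$ are the cycle maps
\begin{equation}\label{e:cl}
\cl_n\colon \CH_0(X)/n\longrightarrow \coh^{2d}(X,\mu_n^{\otimes d})
\end{equation}
and the Brauer-Manin pairing
\begin{equation}\label{e:BM}
\CH_0(X)\times\Br(X)\longrightarrow\Q/\Z .
\end{equation}
They carry the same information. Indeed, the target of \eqref{e:cl} is dual to $\coh^2(X,\mu_n)$, and a cycle is killed by $\cl_n$ exactly when it is orthogonal to $\Br(X)[n]$ (see \cite{Sai89}, \cite{CT95}). Put
$$D(X):=\{z\in T(X)\mid z\text{ is orthogonal to }\Br(X)\}.$$
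This group contains the maximal divisible subgroup of $T(X)$, which has finite index in $T(X)$ according to a conjecture of Colliot-Th\'el\`ene \cite{CT95}. The subject of this paper is whether $D(X)$ can be larger than that subgroup, and whether the maps $\cl_n$ are injective.

For curves the maps $\cl_n$ are injective, by Lichtenbaum's duality \cite{Lic69}. For surfaces they need not be: Parimala and Suresh \cite{PS95} found a counterexample among conic bundles with bad reduction. See \cite{EW16} for more on the role of bad reduction.

\subsection{The setting: good reduction and the prime $p$}
Suppose that $X$ has good reduction. Then $\cl_n$ is injective for $n$ prime to $p$, as a consequence of the work of Saito and Sato \cite{SS10}. So the question concerns the powers of $p$. We are not aware of any earlier example with good reduction in which injectivity fails.

\subsubsection{Products of elliptic curves and Somekawa's conjecture}
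Following Kato, Somekawa \cite{Som90} attached to semi-abelian varieties $G_1,\dots,G_r$ over a field $F$ a group $K(F;G_1,\dots,G_r)$ and, for $n$ invertible in $F$, a Galois symbol
\begin{equation}\label{e:som}
K(F;G_1,\dots,G_r)/n\longrightarrow\coh^r(F,G_1[n]\otimes\dots\otimes G_r[n]).
\end{equation}
He conjectured that this map is injective. When all $G_i$ are $\mathbb{G}_m$, this is part of the Bloch-Kato conjecture. For two elliptic curves one has $K(F;E_1,E_2)\cong T(E_1\times E_2)$ by \cite{RS00}, and the conjecture becomes a case of the question above.

The conjecture does not hold over all fields. Spie\ss{} and Yamazaki \cite{SY09} gave a counterexample with a torus, and a counterexample with elliptic curves over a function field over $\bar\Q$ can be deduced from \cite{Sch02}. For abelian varieties over $p$-adic fields, on the other hand, the known results are positive. Raskind and Spie\ss{} \cite{RS00} treated ordinary and split multiplicative reduction when the $n$-torsion points are rational, and Yamazaki \cite{Yam05} treated split multiplicative reduction in general. Hiranouchi \cite{Hir16} and Gazaki and Leal \cite{GL22} proved injectivity for elliptic curves, under suitable conditions on the ground field, when at most one of the curves has supersingular reduction. For two curves with supersingular reduction the image of \eqref{e:som} was studied in \cite{HH13}, but the injectivity was left open.

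\subsubsection{Infinite Brauer groups in characteristic $p$}
The special fiber in this remaining case has a feature which the other cases lack: its geometric Brauer group has infinite $p$-torsion. Artin \cite{Art74} found this phenomenon for supersingular K3 surfaces and explained it by the presence of a unipotent algebraic group of positive dimension. Its effect on the Brauer-Manin pairing over global fields of characteristic $p$ has recently been studied by Lazda and Skorobogatov \cite{LS26}.

In characteristic zero the $p$-torsion of the geometric Brauer group is finite, so a continuous family of Brauer classes on the special fiber cannot lift to $X$. We will see that it does lift locally for the Zariski topology of the special fiber, and that this is enough to define invariants of zero-cycles.

\subsection{Results and plan of the paper}
Let $X/K$ have good reduction $Y$, and assume that $\Br(\bar Y)[p]$ is infinite. Our main result (Theorem \ref{t:main}) says that there is an integer $N\ge0$, depending only on $Y$, such that for every finite extension $L/K$
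\begin{equation}\label{e:intro}
\dim_{\F_p}\mathrm{Im}\bigl(D(X_L)\to\CH_0(X_L)/p\bigr)\ \ge\ f_L\left\lfloor\frac{e(L/K)-1}{2p^N}\right\rfloor-\dim_{\F_p}\Br(\bar X)[p].
\end{equation}
Here $f_L$ is the absolute residue degree and $e(L/K)$ is the ramification index. Hence, once $L/K$ is ramified enough, $D(X_L)$ is not divisible and none of the maps $\cl_{p^n}$, $n\ge1$, is injective for $X_L$.

The proof occupies four sections. In \S\ref{s:pair} we show that a Brauer class which is defined only Zariski locally on the special fiber can still be paired with $\CH_0(X)$. In \S\ref{s:forms} we express the hypothesis on $Y$ in terms of differential forms. In \S\ref{s:symb} we turn these forms into locally defined Brauer classes $\gamma_u$, indexed by the elements $u\in L$ with a small pole. In \S\ref{s:main} we evaluate the $\gamma_u$ and compare them with $\Br(X_L)$.

In \S\ref{s:ell} we specialize to products of two elliptic curves, where $N=1$. We obtain the following.
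\begin{itemize}
\item If $E_1$ and $E_2$ have good supersingular reduction, then the Galois symbol on $K(L;E_1,E_2)/p^n$ is not injective whenever $e(L/K)>10p$ (Theorem \ref{t:som}).
\item The group $D(E\times E)$ can contain a non-zero cycle $[Q,P]-[Q,0]-[0,P]+[0,0]$ with $P$ of order $p$ (Theorem \ref{t:tors}).
\item For every elliptic curve $E/\Q$ and infinitely many primes $p$, the Galois symbol on $K(F;E,E)/p$ fails to be injective for some number field $F$ (Corollary \ref{c:global}).
\item Over a local field of characteristic $p$, the square of a constant supersingular elliptic curve has infinite $p$-torsion in $\CH_0$ (Theorem \ref{t:equal}).
\end{itemize}

Our bounds over $p$-adic fields are lower bounds only, and they are compatible with Colliot-Th\'el\`ene's finiteness conjecture. They say nothing for unramified extensions of $\Q_p$, where Gazaki and Hiranouchi \cite{GH21} expect the Albanese kernel of a product of curves with good reduction to be $p$-divisible.

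Several of our tools have a history. The description of symbols modulo $p$ by differential forms is due to Kato \cite{Kat82} and Bloch-Kato \cite{BK86}, and \S\ref{s:symb} is a variant of it. The principle that a very ramified $p$-adic field imitates a local field of characteristic $p$ is that of \cite{Del84}. Saito and Sato \cite{SS14} pair one-cycles on a model with cohomology supported on the special fiber, a construction close to that of \S\ref{s:pair}. The evaluation of wild Brauer classes on residue discs was developed there and by Bright and Newton \cite{BN23}; see \cite{KM26} for characteristic $p$. We prove directly the versions that we need.

\subsection{Notation}\label{su:notation}
Except in \S\ref{su:equal}, $K$ is a finite extension of $\Q_p$ with uniformizer $\pi$ and residue field $k$. The prime $p=2$ is allowed. For a finite extension $L/K$ we write $\O_L$, $\m_L$, $k_L$, $\pi_L$ and $\ord_L$ for the ring of integers, its maximal ideal, the residue field, a uniformizer and the normalized valuation. Put $f_L=[k_L:\F_p]$. We let $v$ be the valuation with $v(p)=1$, and we set
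$$\eps:=v(\pi)/2\le 1/2.$$
The invariant map is viewed as an isomorphism $\inv_L\colon\coh^2(L,\mu_p)\to\Z/p$.

Let $\cX$ be a smooth projective $\O_K$-scheme with geometrically connected fibers. Its generic fiber is $X$ and its special fiber is $Y$. A bar over a variety denotes base change to an algebraic closure. We write $\Br_1(X)$ for the kernel of $\Br(X)\to\Br(\bar X)$, and $N_{M/L}$ for the push-forward of cycles from $X_M$ to $X_L$. Cohomology is \'etale unless otherwise stated.

\section{The pairing with locally defined Brauer classes}\label{s:pair}

\subsection{Definition}
Let $\cZ$ be a proper $\O_K$-scheme, with generic fiber $j\colon Z\to\cZ$ and special fiber $i\colon Z_0\to\cZ$. Put $\Psi=i^*Rj_*\mu_p$. Let $\cH^q$ be the sheaf, for the \emph{Zariski} topology of $Z_0$, associated with $V\mapsto\coh^q(V,\Psi)$.

\begin{definition}
We put $G(\cZ):=\Gamma(Z_0,\cH^2)$.
\end{definition}

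This group is contravariant in $\cZ$. Proper base change gives $\coh^q(Z,\mu_p)=\coh^q(Z_0,\Psi)$, so there is a natural map
\begin{equation}\label{e:edge}
\coh^2(Z,\mu_p)\longrightarrow G(\cZ).
\end{equation}

\begin{lemma}\label{l:edge}
The map \eqref{e:edge} is bijective if $\dim Z_0=0$ and surjective if $\dim Z_0=1$.
\end{lemma}

\begin{proof}
It is an edge map of the spectral sequence
$$\coh^a_{\mathrm{Zar}}(Z_0,\cH^b)\Longrightarrow\coh^{a+b}(Z_0,\Psi),$$
whose terms vanish for $a>\dim Z_0$.
\end{proof}

A closed point $x$ of $Z$ with residue field $M$ extends to a morphism $\spec\O_M\to\cZ$. Hence an element $\gamma\in G(\cZ)$ has a value $x^*\gamma\in G(\spec\O_M)=\coh^2(M,\mu_p)$. We put
$$\langle\gamma,x\rangle:=\inv_M(x^*\gamma)\in\Z/p$$
and extend by linearity to zero-cycles. Restriction to a finite extension multiplies the invariant by the degree. So for a morphism $g\colon\cZ'\to\cZ$ and a zero-cycle $z$ on the generic fiber of $\cZ'$ we have
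\begin{equation}\label{e:proj}
\langle g^*\gamma,z\rangle=\langle\gamma,g_*z\rangle .
\end{equation}

\subsection{Reciprocity}

\begin{proposition}\label{p:recip}
The pairing above induces a pairing $G(\cZ)\times\CH_0(Z)\to\Z/p$.
\end{proposition}

\begin{proof}
Take an integral curve in $Z$, and let $g\colon\mathcal C\to\cZ$ be the normalization of its closure. Then $\mathcal C$ is proper over $\O_K$, its generic fiber $C$ is a smooth curve, and its special fiber has dimension one. By \eqref{e:proj}, we must show that $\langle g^*\gamma,\mathrm{div}(h)\rangle=0$ for every non-zero rational function $h$ on $C$.

By Lemma \ref{l:edge}, $g^*\gamma$ comes from a class $\beta\in\coh^2(C,\mu_p)$. Since \eqref{e:edge} is natural, $\langle g^*\gamma,-\rangle$ is the usual pairing \eqref{e:BM} with the image of $\beta$ in $\Br(C)$. That pairing vanishes on principal divisors.
\end{proof}

\section{Differential forms on the special fiber}\label{s:forms}

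Let $Z^1\subset\Omega^1$ be the sheaf of closed one-forms on $Y$, and let $C\colon Z^1\to\Omega^1$ be the Cartier operator. It is surjective, its kernel is $d\O_Y$, and $C(a^p\dlog b)=a\dlog b$.

\subsection{Chains}

\begin{definition}\label{d:chain}
A \emph{chain of length $N\ge0$} on $Y$ consists of an open cover $(V_i)$, forms $\theta_{j,i}\in\Omega^1(V_i)$ for $0\le j\le N$, and closed forms $z_{j,ii'}\in Z^1(V_i\cap V_{i'})$ for $1\le j\le N$, subject to two conditions.
\begin{enumerate}
\item With the convention $z_{0,ii'}=z_{N+1,ii'}=0$, we have
\begin{equation}\label{e:chain}
\theta_{j,i}-\theta_{j,i'}=z_{j,ii'}-Cz_{j+1,ii'}\qquad(0\le j\le N).
\end{equation}
\item The global two-form $\omega$ given by $\omega|_{V_i}=d\theta_{N,i}$ is not zero.
\end{enumerate}
\end{definition}

The forms $d\theta_{N,i}$ glue by the case $j=N$ of \eqref{e:chain}. A chain can be restricted to any refinement of its cover.

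\begin{lemma}\label{l:EE}
A product of two supersingular elliptic curves has a chain of length $1$ for which $\omega$ vanishes nowhere.
\end{lemma}

\begin{proof}
Let $\omega_1,\omega_2$ be the pull-backs of non-zero invariant differentials on the factors. Both are killed by $C$. So on a suitable cover $\omega_1=da_i$, and $a_i-a_{i'}$ is a $p$-th power. Put
$$\theta_{0,i}=0,\qquad\theta_{1,i}=a_i\omega_2,\qquad z_{1,ii'}=(a_i-a_{i'})\omega_2 .$$
Then $z_{1,ii'}$ is closed and killed by $C$, and $\omega=\omega_1\wedge\omega_2$.
\end{proof}

\subsection{Chains and the Brauer group}

\begin{proposition}\label{p:chain}
If $\Br(\bar Y)[p]$ is infinite, then $Y$ has a chain.
\end{proposition}

We need a semilinear form of a piece of Kronecker's theory of matrix pencils.

\begin{lemma}\label{l:pencil}
Let $P,Q$ be finite-dimensional $k$-vector spaces. Let $\iota\colon P\to Q$ be linear and let $C\colon P\to Q$ be $p^{-1}$-linear. Assume that the equation $\iota z=Cz$ has infinitely many solutions in $P\otimes\bar k$. Then there are $N\ge1$ and $z_1,\dots,z_N\in P$ such that
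$$Cz_1=0,\qquad Cz_{j+1}=\iota z_j\quad(1\le j<N),\qquad\iota z_N=0,\qquad z_N\ne0 .$$
\end{lemma}

\begin{proof}
We first claim that the group of solutions is finite if $\iota$ or $C$ is injective. It is enough to show that $\F_p$-independent solutions $y_i$ are $\bar k$-independent. Otherwise take a relation $\sum a_iy_i=0$ of minimal length, with one coefficient equal to $1$. If $\iota$ is injective, applying $C$ gives $\sum a_i^{1/p}y_i=0$. If $C$ is injective, applying $\iota$ gives $\sum a_i^py_i=0$. In both cases minimality forces all $a_i$ to lie in $\F_p$, which is a contradiction.

Now define an increasing sequence of subspaces by $P_0=0$ and $P_{n+1}=C^{-1}(\iota P_n)$. Let $P_\infty$ be their union and put $Q_\infty=\iota P_\infty$, so that $C^{-1}(Q_\infty)=P_\infty$. Both maps send $P_\infty$ to $Q_\infty$, and $C\colon P/P_\infty\to Q/Q_\infty$ is injective. If $\iota$ were injective on $P_\infty$, the claim applied to $P_\infty$ and to $P/P_\infty$ would leave only finitely many solutions. So some $P_N$ contains an element $z_N\ne0$ with $\iota z_N=0$. The definition of the $P_n$ provides $z_{N-1},\dots,z_1$.
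\end{proof}

\begin{proof}[Proof of Proposition \ref{p:chain}]
A global one-form which is not closed is a chain of length $0$. So assume that all global one-forms are closed.

Let $\nu=\mathbb{G}_m/\mathbb{G}_m^p$ on the \'etale site of $\bar Y$. The group $\coh^1(\bar Y,\nu)$ surjects onto $\Br(\bar Y)[p]$, hence is infinite. By \cite[III, Proposition 4.14]{Mil80} there is an exact sequence
$$0\longrightarrow\nu\xrightarrow{\ \dlog\ }Z^1\xrightarrow{\ \iota-C\ }\Omega^1\longrightarrow0,$$
where $\iota$ is the inclusion. The map $1-C$ is surjective on $\coh^0(\bar Y,\Omega^1)$, as it is for any $p^{-1}$-linear endomorphism of a finite-dimensional $\bar k$-vector space. Therefore Lemma \ref{l:pencil} applies to $P=\coh^1(Y,Z^1)$ and $Q=\coh^1(Y,\Omega^1)$.

The Frobenius push-forward of $Z^1$ is coherent, so the resulting classes $z_j$ are represented by \v Cech cocycles on an affine cover. For $0\le j\le N$ the cocycle $z_j-Cz_{j+1}$ is the coboundary of a cochain $\theta_j$ with values in $\Omega^1$. This is \eqref{e:chain}. If $d\theta_N$ were zero, the class $z_N$ would vanish in $\coh^1(Y,Z^1)$.
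\end{proof}

\section{From differential forms to symbols}\label{s:symb}

Let $L/K$ be finite. In \S\ref{su:AS} and \S\ref{su:rho}, $A$ is a flat $\O_L$-algebra such that the pair $(A,\m_LA)$ is henselian, and $B=A[1/p]$. For a real number $t$ we consider the $A$-module
$$B_{>t}:=\{wa\mid w\in L,\ v(w)>t,\ a\in A\}.$$
Thus $B_{>0}=\m_LA$. ``Functorial'' will mean compatible with enlarging $L$ and with homomorphisms between such algebras.

\subsection{Approximate Artin-Schreier classes}\label{su:AS}

\begin{lemma}\label{l:AS}
There is a functorial homomorphism $B_{>-\eps}\to\coh^1(B,\Z/p)$, $c\mapsto[c]$, with the following properties. For $b\in B^\times$, write $[c,b)\in\coh^2(B,\mu_p)$ for the cup product of $[c]$ with the Kummer class of $b$.
\begin{enumerate}
\item[(a)] $[c]=0$ for $c\in B_{>0}$.
\item[(b)] $[c^p]=[c]$ for $c\in B_{>-\eps/p}$.
\item[(c)] $[c,-c)=0$ for $c\in B_{>-\eps}\cap B^\times$.
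\item[(d)] Let $A=\O_L$, $c\in\O_L$ and $b\in L^\times$. Then $[c,b)=\ord_L(b)\,[c,\pi_L)$, and $[c,\pi_L)\ne0$ if and only if $\Tr_{k_L/\F_p}(\bar c)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a primitive $p$-th root of unity $\zeta$ and an element $\kappa\in\Z_p[\zeta]$ with $\kappa^{p-1}=-p$. Note that $v(\kappa^p)>1\ge2\eps$.

Assume first that $L$ is an extension of $\Q_p(\zeta)$, and use $\zeta$ to identify $\Z/p$ with $\mu_p$. Define $[c]$ to be the Kummer class of the unit $1+\kappa^pc$. Consider the polynomial
$$\Phi(T):=\frac{(1+\kappa T)^p-1}{\kappa^p}=T^p-T+\sum_{1<i<p}\lambda_iT^i,\qquad v(\lambda_i)=\frac{i-1}{p-1}.$$
If $c\in\m_LA$, then $\Phi(T)=c$ has a solution in $A$ by Hensel's lemma. Hence $1+\kappa^pc$ is a $p$-th power, which proves (a). Additivity follows from (a) and the identity
$$(1+\kappa^pc)(1+\kappa^pc')=\bigl(1+\kappa^p(c+c')\bigr)(1+\kappa^pc''),\qquad c''=\frac{\kappa^pcc'}{1+\kappa^p(c+c')}\in B_{>0}.$$

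For (b), we have $[\Phi(c)]=0$ because $1+\kappa c$ is a unit. Moreover $\lambda_ic^i\in B_{>0}$, since $\frac{i-1}{p-1}>\frac{i}{2p}$ for $i\ge2$. So $[c^p-c]=0$.

For (c), we use the Steinberg relation $(1-x)\cup(x)=0$, valid when $x$ and $1-x$ are units. It holds in the universal case $\Q(\zeta)[x,x^{-1},(1-x)^{-1}]$, because this ring is a principal ideal domain and so its $\coh^2$ with coefficients in $\mu_p$ injects into that of its fraction field. Taking $x=-\kappa^pc$ gives (c), as $\kappa^p$ is a $p$-th power.

In the situation of (d), the polynomial $\Phi(T)-c$ reduces to $T^p-T-\bar c$. Hence $[c]$ is an unramified character, and it is trivial exactly when $\Tr(\bar c)=0$. Now (d) is the usual formula for the cup product with an unramified character.

For general $L$, put $B'=B\otimes_{\Q_p}\Q_p(\zeta)$. This is a finite product of rings of the type just considered, and it is Galois over $B$ with group $\Delta$ of order $p-1$. So the cohomology of $B$ with coefficients in $\Z/p$ or $\mu_p$ is the $\Delta$-invariant part of that of $B'$. Let $\sigma\in\Delta$ satisfy $\sigma\zeta=\zeta^n$. Then $\sigma\kappa=\tau\kappa$, where $\tau\in\Z_p$ is the Teichm\"uller lift of $n$. Thus $\sigma(1+\kappa^pc)=1+\kappa^p\tau c$. By additivity and (a), its Kummer class is $n$ times that of $1+\kappa^pc$. This means that $[c]\in\coh^1(B',\Z/p)$ is $\Delta$-invariant, so it descends to $B$. The properties descend with it, since $|\Delta|$ is prime to $p$.
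\end{proof}

We will use (c) in the following form. If $c,b\in B^\times$ and $cb\in B_{>-\eps}$, then
\begin{equation}\label{e:st}
[cb,b)=-[cb,-c).
\end{equation}

\subsection{The symbol of a one-form}\label{su:rho}
Say that a ring $R$ is \emph{generated by units} if $R^\times$ generates its additive group. Local rings have this property.

\begin{lemma}\label{l:rho}
Let $R$ be an $\F_p$-algebra generated by units, with a homomorphism $R\to A/\pi A$. Let $w\in L$ satisfy $v(w)>-\eps$. There is a unique additive map
$$\rho_w\colon\Omega^1_R\longrightarrow\coh^2(B,\mu_p)$$
such that $\rho_w(a\dlog b)=[w\tilde a,\tilde b)$ for $a\in R$, $b\in R^\times$ and arbitrary lifts $\tilde a,\tilde b\in A$ of their images. It is functorial in $R$ and $A$, additive in $w$, and zero if $v(w)>0$.
\end{lemma}

\begin{proof}
We may assume $w\ne0$. Note that lifts of units are units, and that $w\pi A\subset B_{>0}$. By Lemma \ref{l:AS} (a), the symbol does not depend on the lift $\tilde a$.

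To see that it does not depend on $\tilde b$, it suffices to show that $[wa_1b_1,b_1)=0$ for all $a_1\in A^\times$ and $b_1\in1+\pi A$. By \eqref{e:st} and Lemma \ref{l:AS} (a), (c),
$$[wa_1b_1,b_1)=-[wa_1b_1,-wa_1)=-[wa_1,-wa_1)=0 .$$
We thus have an additive map on $R\otimes_\Z R^\times$.

The module $\Omega^1_R$ is the quotient of $R\otimes_\Z R^\times$ by the $R$-submodule generated by the sums $\sum n_ib_i\otimes b_i$, where $n_i\in\Z$, $b_i\in R^\times$ and $\sum n_ib_i=0$. Indeed, $\sum n_ib_i\mapsto\sum n_ib_i\otimes b_i$ is a derivation from $R$ to this quotient, and it provides an inverse to $a\otimes b\mapsto a\dlog b$. Given such a relation and $a\in R^\times$, formula \eqref{e:st} gives
$$\sum_in_i\,[w\tilde a\tilde b_i,\tilde b_i)=-\Bigl[w\tilde a\sum_in_i\tilde b_i,\,-w\tilde a\Bigr)=0,$$
because $\sum n_i\tilde b_i\in\pi A$. This proves the existence of $\rho_w$. The other assertions follow from its defining formula.
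\end{proof}

\begin{lemma}\label{l:cartier}
Assume moreover that $R$ is smooth over $k$ and that $v(w^p)>-\eps$. Then $\rho_{w^p}(z)=\rho_w(Cz)$ for every closed form $z\in\Omega^1_R$.
\end{lemma}

\begin{proof}
Again let $w\ne0$. The group of closed forms is generated by the forms $db$ and $a^p\dlog b$, with $a\in R$ and $b\in R^\times$. By \eqref{e:st},
$$\rho_{w^p}(db)=-[w^p\tilde b,-w^p)=-[w^p\tilde b,-1)=-\rho_{w^p}\bigl(b\dlog(-1)\bigr)=0 .$$
By Lemma \ref{l:AS} (b), we have $\rho_{w^p}(a^p\dlog b)=[(w\tilde a)^p,\tilde b)=\rho_w(a\dlog b)$.
\end{proof}

\begin{lemma}\label{l:dvr}
Let $A=\O_L$ and $R=\O_L/\pi$. For $h\in\O_L$ and $0\ne a\in\m_L$ we have $\rho_w(h\,da)=[wha,a)$.
\end{lemma}

\begin{proof}
By additivity we may assume that $h$ is a unit, and we may take $w\ne0$. Since $da=d(1+a)$, formula \eqref{e:st} and Lemma \ref{l:AS} (c) give
$$\rho_w(h\,da)=-[wh(1+a),-wh)=-[wha,-wh)=[wha,a).\qedhere$$
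\end{proof}

\subsection{The classes $\gamma_u$}\label{su:gamma}
From now on we fix a chain of length $N$ on $Y$. Put
$$\fa_L:=\{u\in L\mid v(u)>-\eps/p^N\}.$$
The quotient $\fa_L/\O_L$ is an $\F_p$-vector space of dimension
\begin{equation}\label{e:r}
r(L):=f_L\left\lfloor\frac{e(L/K)-1}{2p^N}\right\rfloor .
\end{equation}

Call an affine open $\cV\subset\cX$ \emph{small} if the coordinate ring $R$ of $V=\cV\cap Y$ is generated by units. Every point of $Y$ has arbitrarily small neighborhoods of this kind: for each $t$ in a finite set of generators of an affine coordinate ring, invert $t$ or $1+t$. The intersection of two small opens is small.

Let $\cV$ be small, and let $A$ be the henselization of $\O(\cV)\otimes_{\O_K}\O_L$ along $\m_L$. Then $\spec A$ is a limit of affine \'etale $\cV_{\O_L}$-schemes with the same special fiber. So we have maps
$$\Omega^1(V)\xrightarrow{\ \rho_w\ }\coh^2(A[1/p],\mu_p)\longrightarrow\coh^2(V_{k_L},\Psi)\longrightarrow\Gamma(V_{k_L},\cH^2),$$
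where $\Psi$ and $\cH^2$ refer to $\cX_{\O_L}$. They are compatible with shrinking $\cV$. We denote the composite by $\rho_w$ as well.

After refining, the cover of our chain comes from small opens. For $u\in\fa_L$ put
$$\gamma_{u,i}:=\sum_{j=0}^N\rho_{u^{p^j}}(\theta_{j,i}).$$
On an overlap, \eqref{e:chain} and Lemma \ref{l:cartier} give
$$\gamma_{u,i}-\gamma_{u,i'}=\sum_{j=1}^N\Bigl(\rho_{u^{p^j}}(z_{j,ii'})-\rho_{u^{p^{j-1}}}(Cz_{j,ii'})\Bigr)=0 .$$
Hence the $\gamma_{u,i}$ glue to an element $\gamma_u\in G(\cX_{\O_L})$. By Proposition \ref{p:recip} we obtain a homomorphism
$$\psi_u:=\langle\gamma_u,-\rangle\colon\CH_0(X_L)\longrightarrow\Z/p .$$

Let $M/L$ be finite, and let $x\in\cX(\O_M)$ be a point specializing into $V_i$. Since $\O_M$ is henselian, $x$ factors through the corresponding $\spec A$. By functoriality,
\begin{equation}\label{e:value}
x^*\gamma_u=\sum_{j=0}^N\rho_{u^{p^j}}(\bar x^*\theta_{j,i})\in\coh^2(M,\mu_p),
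\end{equation}
where $\bar x\in Y(\O_M/\pi)$ is the reduction of $x$ modulo $\pi$.

\begin{proposition}\label{p:psi}
The map $u\mapsto\psi_u$ induces a homomorphism
$$\fa_L/\O_L\longrightarrow\Hom(\CH_0(X_L),\Z/p).$$
For $u\in\fa_L$, a finite extension $M/L$ and $z\in\CH_0(X_M)$, we have
\begin{equation}\label{e:norm}
\psi_u(N_{M/L}z)=\psi_u(z).
\end{equation}
\end{proposition}

\begin{proof}
For $u,u'\in\fa_L$ and $j\le N$, the element $(u+u')^{p^j}-u^{p^j}-u'^{\,p^j}$ has valuation greater than $1-\eps>0$. So $\gamma_u$ is additive in $u$, by Lemma \ref{l:rho}. If $u\in\O_L$, then \eqref{e:value} is a sum of symbols $[c,b)$ with $c\in\O_M$ and $b\in\O_M^\times$. These vanish by Lemma \ref{l:AS} (d). Finally, the formation of $\gamma_u$ commutes with extending $L$, so \eqref{e:norm} is a case of \eqref{e:proj}.
\end{proof}

\section{The kernel for varieties with good reduction}\label{s:main}

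We now prove \eqref{e:intro}. The point is that the $\psi_u$ survive every finite extension of the ground field, whereas each class of $\Br_1(X_L)$ dies in some extension.

\subsection{Evaluation on a residue disc}
Let $M/K$ be finite and let $y\in Y(k_M)$. Choose regular parameters $s_1,\dots,s_d$ of $Y_{k_M}$ at $y$. Let $\delta\in k_M$ be the value at $y$ of the coefficient of $ds_1\wedge ds_2$ in $\omega$.

The ring $\O_M/\pi$ is an Artin local $k_M$-algebra. For $a,b\in\m_M$, there is therefore a point of $Y(\O_M/\pi)$ centered at $y$ with coordinates $(a,b,0,\dots,0)$. Let $x(a,b)\in\cX(\O_M)$ be any lift of it, and put
$$z(a,b):=[x(a,b)]-[x(a,0)]-[x(0,b)]+[x(0,0)]\in A_0(X_M).$$

\begin{lemma}\label{l:box}
Let $u\in\fa_M$ and $a,b\in\m_M$. Assume that $c:=u^{p^N}ab$ is a unit and that $p$ divides $\ord_M(ab)$. Then $\psi_u(z(a,b))\ne0$ if and only if
$$p\nmid\ord_M(b)\qquad\text{and}\qquad\Tr_{k_M/\F_p}(\bar c\,\delta)\ne0 .$$
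\end{lemma}

\begin{proof}
Choose $i$ with $y\in V_i$. On the formal surface $s_3=\dots=s_d=0$, write
$$\theta_{j,i}=f_j\,ds_1+g_j\,ds_2,\qquad f_j,g_j\in k_M[[s_1,s_2]].$$
The alternating sum of the pull-backs of $\theta_{j,i}$ by our four points is
$$\bigl(f_j(a,b)-f_j(a,0)\bigr)\,da+\bigl(g_j(a,b)-g_j(0,b)\bigr)\,db=bF_j\,da+aG_j\,db .$$
Here $F_j,G_j\in\O_M$ can be chosen with residues $\frac{\partial f_j}{\partial s_2}(0)$ and $\frac{\partial g_j}{\partial s_1}(0)$. In particular the residue of $G_N-F_N$ is $\delta$. By \eqref{e:value} and Lemma \ref{l:dvr}, $\psi_u(z(a,b))$ is the invariant of
$$\sum_{j=0}^N\Bigl([u^{p^j}abF_j,\,a)+[u^{p^j}abG_j,\,b)\Bigr).$$

Since $v(u)<0$, we have $u^{p^j}ab\in\m_M$ for $j<N$. These terms vanish by Lemma \ref{l:AS} (a). Since $\ord_M(a)\equiv-\ord_M(b)$ modulo $p$, Lemma \ref{l:AS} (d) shows that the last term is
$$\ord_M(b)\,[c(G_N-F_N),\pi_M).$$
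A second application of (d) gives the result.
\end{proof}

\begin{corollary}\label{c:survive}
Let $u\in\fa_L\setminus\O_L$. For every finite extension $L'/L$, the homomorphism $\psi_u$ is non-zero on $A_0(X_{L'})$.
\end{corollary}

\begin{proof}
By \eqref{e:norm} we may replace $L'$ by a finite extension $M$. Choose $M$ such that $p$ divides $e(M/L)$ and there is a point $y\in Y(k_M)$ at which $\omega$ does not vanish. Number the parameters so that $\delta\ne0$. The integer $m=-\ord_M(u^{p^N})$ is a positive multiple of $p$. Apply Lemma \ref{l:box} with $b=\pi_M$ and $a=\eta\pi_M^{m-1}$, choosing the unit $\eta$ so that the trace is non-zero.
\end{proof}

\subsection{The Albanese kernel}
We use three classical facts. Let $J$ be an abelian variety over $L$, with dual $J^t$.
\begin{enumerate}
\item[(F1)] The group $J(L)$ is compact, and it is the product of a finitely generated $\Z_p$-module and a finite group of order prime to $p$. Its subgroups of finite index are open (\cite[I, Lemma 3.3]{Mil06}).
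\item[(F2)] Tate's pairing identifies $\coh^1(L,J^t)$ with the group of continuous homomorphisms $J(L)\to\Q/\Z$ (\cite[I, Corollary 3.4]{Mil06}). Restriction to a finite extension is adjoint to the norm.
\item[(F3)] Let $\beta\in\Br_1(X_L)$, and assume that its image in $\coh^1(L,\Pic\bar X)$ comes from $\xi\in\coh^1(L,\Pic^0\bar X)$. Then the pairing of $\beta$ with $z\in A_0(X_L)$ is, up to sign, the Tate pairing of $\xi$ with $\alb(z)$ (\cite{Man71}). In particular, $T(X_L)$ is orthogonal to the kernel of $\Br_1(X_L)\to\coh^1(L,\NS\bar X)$.
\end{enumerate}
Recall also that, for a smooth projective geometrically connected curve $C$ over $L$ with Jacobian $J_C$, the group $A_0(C)$ has finite index in $J_C(L)$.

\begin{proposition}\label{p:T}
For every finite extension $L/K$, the map $u\mapsto\psi_u$ induces an injection
$$\fa_L/\O_L\hookrightarrow\Hom(T(X_L),\Z/p).$$
\end{proposition}

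\begin{proof}
Let $J$ be the Albanese variety of $X_L$, and let $I\subset J(L)$ be the image of $A_0(X_L)$. If $C\subset X_L$ is a smooth curve cut out by hyperplanes, then $J_C\to J$ is surjective, so $J_C(L)\to J(L)$ has open image. Hence $I$ has finite index in $J(L)$.

Suppose that $u\in\fa_L\setminus\O_L$ and that $\psi_u$ vanishes on $T(X_L)$. Then $\psi_u=\chi\circ\alb$ on $A_0(X_L)$ for a homomorphism $\chi\colon I\to\Z/p\subset\Q/\Z$. Extend $\chi$ to $J(L)$. Its kernel has finite index, so by (F1) and (F2) it is given by a class in $\coh^1(L,J^t)$. Let $L'/L$ be a finite extension which kills this class. Then $\chi$ vanishes on the norms from $J(L')$. By \eqref{e:norm}, every $z\in A_0(X_{L'})$ satisfies
$$\psi_u(z)=\psi_u(N_{L'/L}z)=\chi\bigl(N_{L'/L}\alb(z)\bigr)=0 .$$
This contradicts Corollary \ref{c:survive}.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{t:main}
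Assume that $Y$ has a chain of length $N$. This holds for some $N$ if $\Br(\bar Y)[p]$ is infinite. Put $b=\dim_{\F_p}\Br(\bar X)[p]$. Let $L/K$ be a finite extension, and let $r(L)$ be as in \eqref{e:r}.
\begin{enumerate}
\item The image of $T(X_L)$ in $\CH_0(X_L)/p$ has dimension at least $r(L)$.
\item The image of $D(X_L)$ in $\CH_0(X_L)/p$ has dimension at least $r(L)-b$.
\end{enumerate}
\end{theorem}

\begin{proof}
The existence of a chain is Proposition \ref{p:chain}. Let $W$ be the dual of the $\F_p$-vector space $\fa_L/\O_L$. For each finite extension $L'/L$, the $\psi_u$ with $u\in\fa_L$ define a map
$$\psi\colon\CH_0(X_{L'})/p\longrightarrow W .$$
These maps commute with norms. Since $\fa_L/\O_L$ injects into $\fa_{L'}/\O_{L'}$, Proposition \ref{p:T} shows that $\psi(T(X_{L'}))=W$. Taking $L'=L$ gives (1).

For (2), note that $\coh^1(L,\NS\bar X)$ is finite. Choose $L'$ so that its restriction to $L'$ is zero. By (F3), $T(X_{L'})$ is orthogonal to the restriction of $\Br_1(X_L)$. So \eqref{e:BM} induces a pairing
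$$T(X_{L'})\times\Gamma\longrightarrow\Q/\Z,\qquad\Gamma:=\Br(X_L)/\Br_1(X_L)\subset\Br(\bar X).$$

Choose finitely many cycles in $T(X_{L'})$ whose images span $W$. By Bertini's theorem in the form of \cite{AK79}, their supports lie on a smooth geometrically connected projective curve $C\subset X_{L'}$. The kernel of $A_0(C)\to\Alb_X(L')$ is a closed subgroup of $J_C(L')$. Let $H$ be its pro-$p$ part. By (F1), $H$ is a finitely generated $\Z_p$-module. It maps to $T(X_{L'})$, and $\psi(H)=W$.

The prime-to-$p$ part of $\Gamma$ is orthogonal to $H$. The pairing with the $p$-primary part $\Gamma[p^\infty]$ gives a homomorphism
$$H\longrightarrow\Hom(\Gamma[p^\infty],\Q_p/\Z_p).$$
It is $\Z_p$-linear, because an element of order $p^n$ is orthogonal to $p^nH$. Let $H_0$ be its kernel. The target is generated over $\Z_p$ by at most $b$ elements, hence so is $H/H_0$. Therefore $\psi(H_0)$ has codimension at most $b$ in $W$. The norms to $L$ of the cycles in $H_0$ belong to $D(X_L)$, and they have the same image in $W$.
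\end{proof}

\begin{corollary}\label{c:main}
If $r(L)>b$, and in particular if $e(L/K)>2p^N(b+1)$, then $D(X_L)$ is not $p$-divisible, and
$$\cl_{p^n}\colon\CH_0(X_L)/p^n\longrightarrow\coh^{2d}(X_L,\mu_{p^n}^{\otimes d})$$
is not injective for any $n\ge1$.
\end{corollary}

\begin{proof}
By the theorem, $D(X_L)$ has an element outside $p\CH_0(X_L)$. Every $\cl_{p^n}$ kills it.
\end{proof}

\begin{corollary}
The conclusions of Corollary \ref{c:main} hold for all sufficiently ramified $L/K$ in each of the following cases.
\begin{enumerate}
\item $Y$ is a supersingular K3 surface.
\item $Y$ is a surface fibered over a curve, with smooth geometrically connected generic fiber, and the Jacobian of that fiber has positive Iwasawa $\mu$-invariant for the constant $\Z_p$-extension.
\end{enumerate}
\end{corollary}

\begin{proof}
The group $\Br(\bar Y)[p]$ is infinite by \cite{Art74} and \cite{Mil76} in the first case, and by \cite[Proposition 3.4.2]{LLSTT21} in the second.
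\end{proof}

\section{The kernel for products of elliptic curves}\label{s:ell}

Let $E_1,E_2$ be elliptic curves over a field $F$, and let $X=E_1\times E_2$. For a finite extension $M/F$ and points $P_i\in E_i(M)$, put
$$\{P_1,P_2\}:=[P_1,P_2]-[P_1,0]-[0,P_2]+[0,0]\in T(X_M).$$
This is the exterior product of $[P_1]-[0]$ and $[P_2]-[0]$, so it is additive in each variable. The group $T(X)$ is generated by the norms $N_{M/F}\{P_1,P_2\}$. In characteristic zero we identify it with $K(F;E_1,E_2)$, by \cite[Corollary 2.4.1]{RS00}.

\subsection{The Galois symbol over $p$-adic fields}

\begin{theorem}\label{t:som}
Let $E_1,E_2$ be elliptic curves over $K$ with good supersingular reduction. For every finite extension $L/K$,
$$\dim_{\F_p}K(L;E_1,E_2)/p\ \ge\ f_L\left\lfloor\frac{e(L/K)-1}{2p}\right\rfloor .$$
If the right-hand side exceeds $4$, and in particular if $e(L/K)>10p$, then the Galois symbol
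$$K(L;E_1,E_2)/p^n\longrightarrow\coh^2(L,E_1[p^n]\otimes E_2[p^n])$$
is not injective for any $n\ge1$.
\end{theorem}

\begin{proof}
The inequality follows from Lemma \ref{l:EE} and Theorem \ref{t:main} (1). By local duality, the target of the Galois symbol is dual to a subgroup of $\Hom(E_1[p^n]\otimes E_2[p^n],\mu_{p^n})\cong(\Z/p^n)^4$. So each of its subgroups is generated by four elements.
\end{proof}

For example, take $E_1=E_2\colon y^2+y=x^3$. Then the Galois symbol modulo $2$ is not injective over $\Q_2(2^{1/21})$.

\subsection{Explicit cycles of order $p$}

\begin{theorem}\label{t:tors}
Let $E/\Q_p$ have good supersingular reduction, and let $P\in E(\bar\Q_p)$ have order $p$. Let $L$ be a finite, tamely ramified extension of $\Q_p$ over which $P$ is defined, with ramification index $e>42p$. Put $X=E\times E$. Then there is a point $Q\in E(L)$ such that $\{Q,P\}$ has order $p$, is not divisible by $p$ in $\CH_0(X_L)$, and is orthogonal to $\Br(X_L)$.
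\end{theorem}

\begin{proof}
We take $K=\Q_p$ and the chain of Lemma \ref{l:EE}. Let $s$ be a parameter of the formal group $\hat E$ over $\Z_p$. The series $[p](s)/s$ has constant term $p$ and Weierstrass degree $p^2-1$. Hence $v(s(P))=1/(p^2-1)$, and $\Q_p(P)$ is tamely ramified, so that fields $L$ as in the statement exist. The integer $\ord_L(s(P))=e/(p^2-1)$ is prime to $p$.

The cycles $\{Q,P\}$ with $Q\in\hat E(\m_L)$ form a subgroup $S\subset T(X_L)$ which is killed by $p$. Apply Lemma \ref{l:box} at the origin, with the parameter $s$ on each factor. Then $\delta\ne0$, and we may take $z(s(Q),s(P))=\{Q,P\}$. Let $u\in\fa_L$ satisfy
$$-p\ord_L(u)>e/(p^2-1).$$
Then we can choose $s(Q)\in\m_L$ so that $u^ps(Q)s(P)$ is any prescribed unit. So $\psi_u$ is non-zero on $S$.

It follows that every $u\in\fa_L$ with $\psi_u(S)=0$ has $-\ord_L(u)\le e/(3p)$. The image of $S$ in $\CH_0(X_L)/p$ therefore has dimension at least
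$$f_L\left(\left\lfloor\frac{e-1}{2p}\right\rfloor-\frac e{3p}\right)\ \ge\ f_L\left(\frac e{6p}-1\right)\ >\ 6 .$$

It remains to show that the subgroup of $S$ orthogonal to $\Br(X_L)$ has codimension at most $6$. By (F3), the pairing with $S$ factors through a quotient $\Gamma'$ of $\Br(X_L)$ which is an extension of a subgroup of $\Br(\bar X)$ by a subgroup of $\coh^1(L,\NS\bar X)$. The group $\NS\bar X$ is free, of rank $\varrho$ say. So $\dim\coh^1(L,\NS\bar X)[p]\le\varrho$, while $\Br(\bar X)\cong(\Q/\Z)^{6-\varrho}$. Hence $\dim\Gamma'/p\le\dim\Gamma'[p]\le6$. As $S$ is killed by $p$, the pairing factors through $\Gamma'/p$.
\end{proof}

\subsection{The Galois symbol over number fields}

\begin{corollary}\label{c:global}
Let $E_1,E_2$ be elliptic curves over a number field $F_0$, with good supersingular reduction at a common place above $p$. Then there is a finite extension $F/F_0$ such that
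$$K(F;E_1,E_2)/p\longrightarrow\coh^2(F,E_1[p]\otimes E_2[p])$$
is not injective. If $E_1=E_2$ is defined over $\Q$, this happens for infinitely many $p$.
\end{corollary}

\begin{proof}
Let $K$ be the completion at the given place, and take $L/K$ with $e(L/K)>10p$. Let $L^h$ be the algebraic closure of $F_0$ in $L$. It is henselian and dense in $L$. So $M^h\mapsto M=M^h\otimes_{L^h}L$ is an equivalence between the finite extensions of $L^h$ and those of $L$, and the two fields have the same absolute Galois group.

The group $E_i(M^h)$ is dense in $E_i(M)$, and $pE_i(M)$ is open. Therefore
$$K(L^h;E_1,E_2)/p\longrightarrow K(L;E_1,E_2)/p$$
is surjective. By Theorem \ref{t:som} its source has dimension at least $5$, while $\coh^2(L^h,E_1[p]\otimes E_2[p])$ has dimension at most $4$. So the Galois symbol over $L^h$ kills a non-zero element. Both sides commute with filtered unions of fields. Hence this element comes from an element of the kernel over a number field $F\subset L^h$.

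The last assertion follows from Elkies' theorem \cite{Elk87} that an elliptic curve over $\Q$ has infinitely many supersingular primes.
\end{proof}

\subsection{Local fields of characteristic $p$}\label{su:equal}
In equal characteristic there is no restriction on the pole of $u$, and the classes $\gamma_u$ are true Brauer classes.

\begin{theorem}\label{t:equal}
Let $E$ be a supersingular elliptic curve over a finite field $k$ of characteristic $p$. Let $K=k((t))$ and $X=(E\times E)_K$. Then $T(X)/p$ and $T(X)[p]$ are both infinite.
\end{theorem}

\begin{proof}
For a $K$-algebra $B$, $c\in B$ and $b\in B^\times$, let $[c,b)\in\Br(B)$ be the class of the cyclic algebra attached to $b$ and to the equation $T^p-T=c$. This symbol is additive in $c$ and multiplicative in $b$. It satisfies $[c^p,b)=[c,b)$, and $[c,-c)=0$ when $c$ is a unit. For $B=K$ it also satisfies (a) and (d) of Lemma \ref{l:AS} (\cite[XIV, \S5]{Ser79}).

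The proofs of Lemmas \ref{l:rho}--\ref{l:dvr} therefore apply to a homomorphism $R\to B$ and to any $w\in K$, with no lifts to be chosen. Take the chain of Lemma \ref{l:EE}. For $u\in K$, the classes $\rho_{u^p}(\theta_{1,i})\in\Br((V_i)_K)$ agree on overlaps. Since $X$ is regular, the Mayer-Vietoris sequence glues them to a class $\gamma_u\in\Br(X)[p]$, which is additive in $u$.

The proof of Lemma \ref{l:box} applies with $\O_K$ in place of $\O_M/\pi$. Let $u\notin\O_K$. Take $b=t$ and $a=c/(u^pt)$, for a unit $c$ with $\Tr(\bar c\,\delta)\ne0$. We find that $\gamma_u$ pairs non-trivially with a cycle $\{Q,P\}\in T(X)$. As $K/\O_K$ is infinite, so is $T(X)/p$.

To finish, it is enough to show that $T(X)$ has finite exponent. By a norm argument we may enlarge $k$, so that $E$ has endomorphisms $\phi,\phi'$ with $\alpha:=\phi\phi'-\phi'\phi\ne0$. Let $M/K$ be finite, and let $\sigma$ be any endomorphism of $E$. The map $P\mapsto\{P,\sigma P\}$ on $E(M)$ is additive, being a sum of push-forwards of $[P]-[0]$. So $\{P,\sigma Q\}+\{Q,\sigma P\}=0$. Combining this with the case $\sigma=1$ gives $\{P,\sigma Q\}=\{\sigma P,Q\}$. Therefore
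$$\{\phi\phi'P,Q\}=\{\phi'P,\phi Q\}=\{P,\phi'\phi Q\}=\{\phi'\phi P,Q\},$$
that is, $\{\alpha P,Q\}=0$. Replacing $P$ by its image under the dual isogeny shows that $\deg(\alpha)$ kills every $\{P,Q\}$, and hence kills $T(X)$.
\end{proof}

\end{document}
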